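\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\tc}{\mathcal{T}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Real Curves through Random Points]{Real Curves through Random Points in Projective Spaces of Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

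\begin{abstract}
We show that the main enumerative consequences of Welschinger's invariants hold in every dimension and every genus, for all but an exponentially small proportion of point configurations.

Fix $n\geq2$ and $g\geq0$, and let $d$ be the least degree of a complex curve of genus $g$ through $k$ general points of $\cc\pp^n$. With probability $1-O(e^{-ck})$, a random set of $k$ points of $\rr\pp^n$ lies on a real curve of genus $g$ and degree $d$. When the number $N$ of complex curves is finite, at least $c^kN$ of them are real, and both numbers have logarithm $k\log k+O(k)$.

The conclusion holds for every generic configuration which is sufficiently equidistributed. The topological type of the curves can be prescribed, and there is a version with conjugate pairs of points. The proof glues long chains of rational curves, with estimates that do not depend on the length of the chain.
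\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives lower bounds for the number of real curves through a configuration of points in $\rr\pp^n$, in every dimension and every genus. We first recall where the problem comes from, and then go through the results.

Let $n\geq2$ and $g\geq0$, and let $k,d$ be large integers with
\[
(n-1)k=(n+1)d-(n-3)(g-1).
\]
Through $k$ generic points of $\cc\pp^n$ there passes a finite number $N_\cc$ of curves of degree $d$ and genus $g$. If the points are real, the number $N_\rr$ of real curves among these depends on their position, and it is not clear that there are any. For rational plane curves this question appears in \cite{DK}. Welschinger \cite{W1,W2} proved that for $g=0$ and $n=2,3$ a signed count of the real curves is independent of the points, and so bounds $N_\rr$ from below. Itenberg, Kharlamov and Shustin \cite{IKS1,IKS2} deduced that real rational plane curves always exist, and that $\log N_\rr\sim\log N_\cc$. Brugall\'e and Mikhalkin \cite{BM} announced the same for $n=3$ and odd $d$.

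Solomon \cite{So} interpreted Welschinger's numbers as counts of holomorphic discs. In higher dimensions these counts have boundary corrections, which can be organized by $A_\infty$ algebras. This led to the open Gromov-Witten invariants of $\rr\pp^n\hookrightarrow\cc\pp^n$. They were defined by Solomon and Tukachinsky \cite{ST1,ST2} for odd $n$, and by Zernik \cite{Z2,Z3} for even $n$, following the formalism he set up for this purpose in \cite{Z1}. See \cite{HH,Kos} for recent developments. The corrections involve linking numbers of curves of lower degree (cf. \cite{Ch}), and for $n\geq4$ the invariants with real point constraints are not known to bound $N_\rr$.

Lower bounds are known when $n$ is odd and no constraint is real \cite{GZ}, and in positive genus on certain del Pezzo surfaces \cite{Sh}. Tropical methods \cite{Mi,BM} apply to very degenerate configurations. To our knowledge, for $n\geq4$ and typical real points nothing better than $N_\rr\equiv N_\cc\bmod2$ has been available in large degree. Moreover, no positive bound can hold for all $n$, all large $d$ and all generic configurations. Koll\'ar \cite{Kol} found, for every even $d$, an open set of configurations of $2d$ points in $\rr\pp^3$ which lie on no real rational curve of degree $d$.

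Koll\'ar's points lie close to an elliptic curve. Our main result, Theorem \ref{thm:main}, says that once the points are spread out, real curves are abundant. For all $n$ and $g$, every generic configuration of $k$ real points which is sufficiently equidistributed satisfies
\begin{equation}\label{eq:intro}
c^kN_\cc\leq N_\rr\leq N_\cc,\qquad\log N_\rr=k\log k+O(k),
\end{equation}
with $c>0$ independent of $k$. In particular, random points violate (\ref{eq:intro}) with exponentially small probability, see Corollary \ref{cor:random}. For $k$ real points and $l$ conjugate pairs we obtain at least $c^{k+2l}\,k!\,l!$ real curves. Random constraints in real enumerative geometry were studied by B\"urgisser and Lerario \cite{BL}, who considered the expected number of solutions of Schubert problems. We use no signed count. We do not decide whether, for even $n\geq4$, real rational curves exist through \emph{every} generic configuration.

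Section \ref{sec:statement} contains the definitions and the precise statements.

In Section \ref{sec:chains} we introduce a periodic chain of rational curves, whose components alternate between lines and curves of degree $n-2$. Smoothing its nodes while passing through given points amounts to an explicit system of moment equations. The chain is designed so that these equations decouple to leading order. Lemma \ref{lem:estimates}, which is the heart of the paper, bounds the errors uniformly in the length of the chain.

In Section \ref{sec:gluing} we attach such chains to a fixed curve of genus $g$, supplied by the interpolation theorem of \cite{ALY,LV}, and solve the equations using Brouwer's theorem. The outcome is Proposition \ref{prop:gluing}: a real curve of minimal degree passes through any sequence of points which follows a certain pattern with a fixed tolerance. The separation of scales is borrowed from Viro's patchworking \cite{Vi}. The idea of gluing arbitrarily many rational curves with estimates in a supremum norm goes back to Gromov \cite{Gr}, and was carried out in other settings in \cite{Go,MT}. The difficulty here is that the degree is minimal, so the smoothing parameters are not at our disposal and have to be solved for.

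In Section \ref{sec:tiling} we show that an equidistributed set of $k$ points can be arranged in this pattern in $c^kk!$ ways, and that different arrangements give different curves. To use up all of the points we adapt the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. The appendix contains the matching upper bound for $N_\cc$.

\subsection{Some conventions}

The integers $n\geq2$ and $g\geq0$ are fixed throughout. We write $\ff$ for either of the fields $\rr,\cc$, and set $G_\ff=SL_{n+1}(\ff)$. This group is connected and acts 2-transitively on $\ff\pp^n$. Vectors carry the Euclidean norm and matrices the operator norm. Products, quotients and powers of vectors are taken entry by entry.

A \emph{curve of genus $g$} in $\cc\pp^n$ is an irreducible algebraic curve whose normalization has genus $g$. It is \emph{real} if it is invariant under conjugation. Its \emph{topological type} is then the homeomorphism type of the normalization together with the induced involution. We fix a topological type $\tc$ of genus $g$ whose involution has fixed points.

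We also fix probability measures $\mu_\ff$ on $\ff\pp^n$ which are absolutely continuous and have full support, for example the uniform measures. The letters $c,C$ denote positive constants which may change from line to line.

\section{\label{sec:statement}Real curves through a configuration of points}

\subsection{Basic definitions}

For a positive integer $K$, let $d(K)$ be the least integer $d$ with
\begin{equation}\label{eq:dimension}
(n-1)K\leq(n+1)d-(n-3)(g-1).
\end{equation}
We call $K$ \emph{rigid} if equality holds for $d=d(K)$. This is the case whenever $K\equiv2-2g\bmod(n+1)$. Note that
\begin{equation}\label{eq:step}
d(K+n+1)=d(K)+n-1.
\end{equation}

Let $\mm_{g,K}(d)$ be the moduli space of tuples $(\Sigma,x_1,\dots,x_K,f)$, where $\Sigma$ is a smooth curve of genus $g$, the $x_i$ are distinct points, and $f:\Sigma\to\cc\pp^n$ has degree $d$. Let $\ev:\mm_{g,K}(d)\to(\cc\pp^n)^K$ be the evaluation map. If $K\geq2g+3$, pointed curves have no automorphisms. If also $d\geq2g$, then $\mm_{g,K}(d)$ is open in a projective bundle over the universal Picard variety of $\mm_{g,K}$. It is therefore smooth and irreducible, carries a universal family, and
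\begin{equation}\label{eq:dimM}
\dim\mm_{g,K}(d)=(n+1)d-(n-3)(g-1)+K.
\end{equation}
We will need the following special case of \cite[Theorem 1.2]{LV}; see also \cite{ALY}. The bound on $d$ excludes the exceptional cases of that theorem.

\begin{thm}\label{thm:LV}
If $K\geq2g+3$, $d\geq\max(2g,g+n,11)$ and (\ref{eq:dimension}) holds, then $\ev:\mm_{g,K}(d)\to(\cc\pp^n)^K$ is dominant.
\end{thm}

\begin{lem}\label{lem:generic}
For large $K$ there is a dense Zariski open subset of $(\cc\pp^n)^K$, invariant under permutations and consisting of tuples $p$ of distinct points, on which the following hold.

(a) Every map of degree at most $d(K)$ from a smooth curve of genus $g$, whose image contains $p$, has degree $d(K)$ and is birational onto its image.

(b) If $K$ is rigid, the number $N_\cc(K)$ of curves of genus $g$ and degree $d(K)$ through $p$ is finite and independent of $p$. Every $p_i$ is a smooth point of each of these curves.
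\end{lem}

\begin{proof}
Write $d=d(K)$. The $K$-pointed maps of genus at most $g$ and degree at most $d/2$ form a family of dimension at most $(n+1)d/2+K+C$, which is less than $nK$ for large $K$. By (\ref{eq:dimM}) and the minimality of $d$, the maps of genus $g$ and degree strictly between $d/2$ and $d$ also form a family of dimension less than $nK$. Remove the closures of the images of these families under $\ev$. A multiple cover of degree at most $d$ factors through a map in the first family, so (a) follows.

If $K$ is rigid then $\dim\mm_{g,K}(d)=nK$, so the fibers of $\ev$ over a dense open set are finite and have constant cardinality. The birational maps which send a marked point to a singular point of the image form a constructible subset of smaller dimension. Removing the closure of its image gives (b).
\end{proof}

\begin{defn}
(a) A \emph{real configuration} is a pair $P=(P_\rr,P_\cc)$, where $P_\rr\subset\rr\pp^n$ has $k$ elements and $P_\cc\subset\cc\pp^n$ has $l$ elements. It stands for the $K=k+2l$ points of $P_\rr$, $P_\cc$ and $\overline{P_\cc}$. It is \emph{generic} if these points lie in the open set of Lemma \ref{lem:generic}. We denote by $N_\rr(P)$ the number of real curves of type $\tc$ and degree $d(K)$ through them.

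(b) A nonempty finite set $Q\subset\ff\pp^n$ is \emph{$\varepsilon$-distributed} if
\[
\Big|\frac1{|Q|}\sum_{x\in Q}\psi(x)-\int\psi\,d\mu_\ff\Big|\leq\varepsilon
\]
for every function $\psi$ which is 1-Lipschitz for the Fubini-Study metric. A nonempty real configuration is \emph{$\varepsilon$-distributed} if each $P_\ff$ is either empty or $\varepsilon$-distributed.
\end{defn}

Since $(\rr\pp^n)^k\times(\cc\pp^n)^l$ is the real locus of a real form of $(\cc\pp^n)^K$, almost every real configuration is generic. Since $\mu_\ff$ has no atoms, the cardinality of an $\varepsilon$-distributed set tends to infinity as $\varepsilon\to0$.

\subsection{Statement of results}

\begin{thm}\label{thm:main}
There exist $\varepsilon,c>0$, depending only on $n,g,\tc,\mu_\rr,\mu_\cc$, such that the following hold for every generic $\varepsilon$-distributed real configuration $P$ of $k$ real points and $l$ conjugate pairs. Put $K=k+2l$.

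(a) There is a real curve of type $\tc$ and degree $d(K)$ through $P$.

(b) If $K$ is rigid, then $N_\rr(P)\geq c^K\,k!\,l!$.
\end{thm}

The proof is completed in \S\ref{sub:proof}.

\begin{cor}\label{cor:random}
Let $P$ consist of $k$ independent $\mu_\rr$-random points of $\rr\pp^n$. With probability at least $1-Ce^{-ck}$, the least degree of a real curve of type $\tc$ through $P$ equals the least degree of a complex curve of genus $g$ through $P$, and if $k$ is rigid then
\[
c^kN_\cc(k)\leq N_\rr(P)\leq N_\cc(k),\qquad\left|\log N_\rr(P)-k\log k\right|\leq Ck.
\]
\end{cor}

\begin{proof}
The 1-Lipschitz functions vanishing at a given point form a compact set in the supremum norm. Hoeffding's inequality, applied to a finite $\varepsilon/4$-net of this set, shows that $P$ is $\varepsilon$-distributed with probability at least $1-Ce^{-ck}$. Now use Theorem \ref{thm:main}, Lemma \ref{lem:generic}, and the bound $N_\cc(k)\leq C^kk!$ of Proposition \ref{prop:upper}.
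\end{proof}

\begin{example}
With probability exponentially close to 1, a random set of $5j+2$ points of $\rr\pp^4$ lies on $j^{5j}e^{O(j)}$ real rational curves of degree $3j+1$. Likewise, $2d$ random points of $\rr\pp^3$ lie on $d^{2d}e^{O(d)}$ real rational curves of degree $d$. This includes even $d$, where Welschinger's invariant vanishes. Koll\'ar's examples show that the distribution hypothesis cannot be omitted from Theorem \ref{thm:main}.
\end{example}

\section{\label{sec:chains}Chains of rational curves}

A meromorphic function with values in $\cc^{n+1}$ defines a map to $\cc\pp^n$. Adding a simple pole raises the degree by one and makes the map pass through the point spanned by the residue. A common zero of the components lowers the degree by one. In view of (\ref{eq:step}), we want to add $m(n+1)$ poles with residues in prescribed directions, in such a way that a common zero of order $2m$ appears. In this section we set up the equations for this and estimate them.

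\subsection{The periodic model}

Write $\ff^{n+1}=\ff^3\oplus W$ with $W=\ff^{n-2}$. Let $e_j$ be the standard basis of $\ff^3$, with $j$ read modulo 3, and let $e_j^*$ be the dual functionals, extended by zero on $W$. Choose affinely independent real vectors $\omega_1,\dots,\omega_{n-1}\in W$. Put
\[
\mathsf a_i=\frac1{n-1},\quad\mathsf c_i=\frac{2i}{n(n-1)},\quad A_j=e_j+\sum_{i=1}^{n-1}\mathsf a_i\omega_i,\quad B_j=e_j+\sum_{i=1}^{n-1}\mathsf c_i\omega_i .
\]
Note that $\sum\mathsf a_i=\sum\mathsf c_i=1$.

For $b\geq1$ let $n_b=n-1$ if $b$ is odd and $n_b=2$ if $b$ is even. We define a matrix $Y_b:\ff^{n_b}\to\ff^{n+1}$ and vectors $\alpha_b^0,\gamma_b^0\in\ff^{n_b}$ as follows.
\[
\begin{array}{c|c|c|c}
b&\text{columns of }Y_b&\alpha_b^0&\gamma_b^0\\\hline
2j-1&-(e_j+\omega_i),\quad1\leq i\leq n-1&\mathsf a&\mathsf c\\
2j&\frac12(B_j+A_{j+1}),\quad\frac12(B_j-A_{j+1})&(1,1)&(1,-1)
\end{array}
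\]
These data have period 6 in $b$. The entries of $\theta_b^0=\gamma_b^0/\alpha_b^0$ are distinct and nonzero, and
\begin{equation}\label{eq:model}
\begin{gathered}
Y_{2j-1}\alpha^0_{2j-1}=-A_j,\qquad Y_{2j-1}\gamma^0_{2j-1}=-B_j,\\
Y_{2j}\big(\alpha^0_{2j}(\theta^0_{2j})^q\big)=\begin{cases}B_j&q\text{ even,}\\A_{j+1}&q\text{ odd.}\end{cases}
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{eq:node}
Y_{a-1}\gamma_{a-1}^0+Y_a\alpha_a^0=0\qquad(a\geq2).
\end{equation}

Set $\eta_{2j-1}=e_{j+1}^*$ and $\eta_{2j}=e_{j-1}^*$, and let $\pi_a$ be the orthogonal projection of $\ff^{n+1}$ onto $\ker\eta_a$. Define linear maps
\begin{align*}
L_1&:\ff\oplus\ff^{n_1}\to\ff^{n+1},&L_1(u,\dot\alpha)&=uB_0+Y_1\dot\alpha,\\
L_a&:\ff^{n_{a-1}}\oplus\ff^{n_a}\to\ff^{n+1},&L_a(\dot\gamma,\dot\alpha)&=Y_{a-1}\dot\gamma+Y_a\dot\alpha\qquad(a\geq2).
\end{align*}
The image of $Y_{2j-1}$ is $\ff e_j\oplus W$, so the image of $L_a$ is $\ker\eta_a$ for every $a\geq1$. Let $Z_a$ be the orthogonal complement of $\ker L_a$, and let $L_a^{-1}:\ker\eta_a\to Z_a$ denote the inverse of $L_a|_{Z_a}$. By periodicity, its norm is bounded independently of $a$.

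Now let $\delta>0$ be small. Put $Y_{2j}^\delta=Y_{2j}$, and let $Y^\delta_{2j-1}$ be obtained by subtracting
\[
\delta^3e_{j+1}+\delta^5e_{j-1}
\]
from every column of $Y_{2j-1}$.

\begin{defn}\label{def:chain}
We call $h,h'\in G_\ff$ \emph{adjacent} if $h^{-1}h'$ and its inverse are within $\delta^6$ of the identity. A \emph{$\delta$-chain over $\ff$} of length $2m$, starting at $h_0\in G_\ff$, is a sequence of matrices $X_b:\ff^{n_b}\to\ff^{n+1}$ and elements $h_b\in G_\ff$, $1\leq b\leq2m$, such that $h_b$ is adjacent to $h_{b-1}$ and
\[
\|h_b^{-1}X_b-Y_b^\delta\|\leq\delta^6 .
\]
The \emph{points} of the chain are the $m(n+1)$ points $[X_{b,i}]\in\ff\pp^n$ spanned by the columns. Those with a given $b$ form the $b$-th \emph{block}.
\end{defn}

The frames $h_b$ may drift arbitrarily far from $h_0$. This will allow a chain to visit all of $\ff\pp^n$.

\begin{rem}
Here is the picture behind the model. An even block spans a line. An odd block spans a subspace of codimension two which meets both neighbouring lines. It carries a rational curve of degree $n-2$ through the points of the block and the two intersection points (for $n=2$ this component is contracted). Passing from $Y_b$ to $Y_b^\delta$ pushes the subspace off both lines. To leading order, smoothing either node of this component closes the gap at its other node and affects no other gap. This is the meaning of (\ref{eq:normal}) below.
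\end{rem}

\subsection{The moment equations}

Let $\delta_a=\delta^5$ for odd $a$ and $\delta_a=\delta^3$ for even $a$. Let $a\mapsto a'$ be the involution which exchanges $2j-1$ and $2j$ for every $j$. Fix a $\delta$-chain of length $2m>0$. Our unknowns range over the compact convex set
\[
\bb=\prod_{a=1}^{2m}\big\{(z_a,\tau_a)\in Z_a\times\ff\;:\;|z_a|\leq\delta^2,\ |\tau_a-\delta_a|\leq\delta_a/2\big\}.
\]
A point of $\bb$ determines $u\in\ff$ and $\alpha_b,\gamma_b,\theta_b\in\ff^{n_b}$ by
\begin{gather*}
z_1=(u,\alpha_1-\alpha_1^0),\qquad z_a=(\gamma_{a-1}-\gamma_{a-1}^0,\alpha_a-\alpha_a^0)\quad(a\geq2),\\
\gamma_{2m}=\gamma_{2m}^0,\qquad\theta_b=\gamma_b/\alpha_b .
\end{gather*}
For $0\leq a,b\leq2m$ put
\[
\rho_b=\tau_1\cdots\tau_b,\qquad
\kappa_{a,b}=\begin{cases}\prod_{j=a+1}^{b}\tau_j^{\,j-a}&b\geq a,\\[2pt]\prod_{j=b+1}^{a-1}\tau_j^{\,a-j}&b<a.\end{cases}
\]
Comparing the exponents of each $\tau_j$ gives
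\begin{equation}\label{eq:kappa}
\kappa_{a,b}=\kappa_{a,0}\,\kappa_{0,b}\,\rho_b^{-a}.
\end{equation}
We define poles and residues by
\begin{equation}\label{eq:poles}
y_{b,i}=u+\rho_b/\theta_{b,i},\qquad r_{b,i}=\kappa_{0,b}\,\alpha_{b,i}\,\theta_{b,i}^{-b}\,X_{b,i}.
\end{equation}

Let $\phi$ be a holomorphic map from the unit disc to $\cc^{n+1}$, and consider
\begin{equation}\label{eq:local}
\phi(w)+\sum_{b,i}\frac{r_{b,i}}{y_{b,i}-w}.
\end{equation}
The coefficient of $(w-u)^{a-1}$ in the Taylor series of $1/(y-w)$ at $u$ is $(y-u)^{-a}$. By (\ref{eq:kappa}), the corresponding coefficient of (\ref{eq:local}) is $E_a/\kappa_{a,0}$, where
\begin{equation}\label{eq:E}
E_a=\kappa_{a,0}\frac{\phi^{(a-1)}(u)}{(a-1)!}+\sum_{b=1}^{2m}\kappa_{a,b}\,X_b\big(\alpha_b\theta_b^{\,a-b}\big).
\end{equation}
Thus (\ref{eq:local}) vanishes to order at least $2m$ at $u$ if and only if $E_1=\dots=E_{2m}=0$.

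\begin{lem}\label{lem:estimates}
Let $h_0\in G_\ff$ and $M>0$. Let $\phi_0$ be a bounded holomorphic map from the unit disc to $\cc^{n+1}$ with
\[
\phi_0(0)=h_0A_1,\qquad\phi_0'(0)=h_0B_0 .
\]
For sufficiently small $\delta$, the following hold for every $\delta$-chain starting at $h_0$ and every point of $\bb$.

(a) The $y_{b,i}$ are distinct, differ from $u$, and are $O(\delta^2)$. The $r_{b,i}$ are nonzero, and $\sum|r_{b,i}|=O(\delta^5)$.

(b) If $b<\tilde b$ then $|y_{b,i}-y_{2m,1}|>|y_{\tilde b,\tilde\imath}-y_{2m,1}|$ for all $i,\tilde\imath$.

(c) If $\sup|\phi-\phi_0|\leq M\delta^4$, then for $1\leq a\leq2m$ we have
\begin{align}
h_a^{-1}E_a&=L_az_a+O(\delta^3),\label{eq:tangential}\\
\eta_a(h_a^{-1}E_a)&=\tau_{a'}-\delta_{a'}+O(\delta\cdot\delta_{a'}).\label{eq:normal}
\end{align}
The bound on $\delta$ and the implied constants depend only on $n,h_0,\phi_0,M$. In particular they do not depend on $m$ or $a$. The constants in (a) do not depend on $M$.
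\end{lem}

\begin{proof}
The vectors $\alpha_b,\theta_b$ are within $O(\delta^2)$ of $\alpha^0_b,\theta_b^0$. So their entries are bounded above and away from zero, and the entries of $\theta_b$ are distinct. We have $0<|\tau_b|\leq2\delta^3$. Definition \ref{def:chain} gives $\|h_a^{-1}h_b\|\leq2^{|a-b|}$, and
\begin{equation}\label{eq:frames}
\|h_a^{-1}X_b\|\leq C\,2^{|a-b|},\qquad h_a^{-1}X_b=Y_b^\delta+O(\delta^6)\ \text{ if }|a-b|\leq2 .
\end{equation}

The distance $|y_{b,i}-u|$ is comparable to $|\rho_b|$, and $|\rho_{b+1}|\leq2\delta^3|\rho_b|$. This proves (b) and the assertions of (a) about the poles. Since $|\kappa_{0,b}|\leq2\delta^5(2\delta^3)^{b-1}$, we have $0<|r_{b,i}|\leq C^b\delta^5(2\delta^3)^{b-1}$. Summing over $b$ completes the proof of (a).

We prove (c). We treat the first term of (\ref{eq:E}) as the term $b=0$. Write every index as $b=a+q$ or $b=a-1-q$ with $q\geq0$. Then $\kappa_{a,b}$ is a product of $q(q+1)/2$ factors $\tau_\bullet$. We estimate the terms of $h_a^{-1}E_a$ according to the value of $q$. Let $j$ be such that $a\in\{2j-1,2j\}$.

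\textbf{Terms with $q\geq2$.} Here $|\kappa_{a,b}|\leq(2\delta^3)^{q+1}$. The vector multiplying $\kappa_{a,b}$ has norm at most $C^{q+1}$. For $b\geq1$ this follows from (\ref{eq:frames}). For $b=0$ we have $q=a-1$, and it follows from Cauchy's estimate and $\|h_a^{-1}\|\leq2^a\|h_0^{-1}\|$. Together these terms contribute $O(\delta^9)$.

\textbf{Terms with $q=0$.} These are $b=a-1$ and $b=a$, and $\kappa_{a,b}=1$. The odd index among the two is $2j-1$. For $a\geq2$, by (\ref{eq:frames}) and (\ref{eq:node}) their sum is
\begin{multline*}
Y_{a-1}^\delta\gamma_{a-1}+Y_a^\delta\alpha_a+O(\delta^6)\\
=L_az_a-\big(1+O(\delta^2)\big)\big(\delta^3e_{j+1}+\delta^5e_{j-1}\big)+O(\delta^6).
\end{multline*}
The scalar $1+O(\delta^2)$ is the sum of the entries of $\alpha_{2j-1}$ or of $\gamma_{2j-1}$. For $a=1$ we have $h_1^{-1}\phi(u)=A_1+uB_0+O(\delta^4)$, so the same formula holds with $O(\delta^4)=O(\delta\cdot\delta_2)$ in place of $O(\delta^6)$. In all cases the sum is $L_az_a+O(\delta^3)$. Since $\eta_aL_a=0$ and $\eta_a(\delta^3e_{j+1}+\delta^5e_{j-1})=\delta_{a'}$, the value of $\eta_a$ on it is $-\delta_{a'}+O(\delta\cdot\delta_{a'})$.

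\textbf{Terms with $q=1$.} These are $b=a+1$, with $\kappa_{a,b}=\tau_{a+1}$, and $b=a-2$, with $\kappa_{a,b}=\tau_{a-1}$. Both terms are $O(\delta^3)$, which completes the proof of (\ref{eq:tangential}).

One of the two indices is odd: it is $2j-3$ if $a=2j-1$, and $2j+1$ if $a=2j$. This term is absent if $a=1$ or $a=2m$. Otherwise $\kappa_{a,b}=O(\delta_{a'})$, and $\eta_aY_b=0$ because $e_{j+1}^*(e_{j-1})=e_{j-1}^*(e_{j+1})=0$. So it contributes $O(\delta^3\delta_{a'})$ to (\ref{eq:normal}).

The term with even index is always present, and has $\kappa_{a,b}=\tau_{a'}$. If $a=2j-1$ then $b=2j$, and by (\ref{eq:model}) the term is $\tau_{a'}(A_{j+1}+O(\delta^2))$. If $a=2j$ then $b=2j-2$, and the term is $\tau_{a'}(B_{j-1}+O(\delta^2))$. This includes the case $a=2$, since $h_2^{-1}\phi'(u)=B_0+O(\delta^2)$. In both cases the value of $\eta_a$ on the term is $\tau_{a'}+O(\delta^2\delta_{a'})$. Adding up the contributions gives (\ref{eq:normal}).
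\end{proof}

Given a point of $\bb$ and a map $\phi$, which we require to be real on the real axis if $\ff=\rr$, define a new tuple by
\begin{equation}\label{eq:update}
\hat z_a=z_a-L_a^{-1}\pi_a(h_a^{-1}E_a),\qquad\hat\tau_{a'}=\tau_{a'}-\eta_a(h_a^{-1}E_a)\qquad(1\leq a\leq2m).
\end{equation}

\begin{cor}\label{cor:selfmap}
In the situation of Lemma \ref{lem:estimates}(c), and for $\delta$ below a bound independent of $m$, we have $(\hat z,\hat\tau)\in\bb$. If $(\hat z,\hat\tau)=(z,\tau)$, then (\ref{eq:local}) vanishes to order at least $2m$ at $u$.
\end{cor}

\begin{proof}
By (\ref{eq:tangential}) and (\ref{eq:normal}), $\hat z_a=O(\delta^3)$ and $\hat\tau_a=\delta_a+O(\delta\cdot\delta_a)$. If the tuple is unchanged then $\pi_a$ and $\eta_a$ both vanish on $h_a^{-1}E_a$, so $E_a=0$ for every $a$.
\end{proof}

\section{\label{sec:gluing}Attaching chains to a curve}

We now attach three chains to a fixed real curve of genus $g$, which we call the \emph{core}: a real chain at a real point, and a conjugate pair of complex chains at a conjugate pair of points. Fix $K_*\geq2g+3$ with $d(K_*)\geq\max(2g,g+n,11)$.

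\begin{prop}\label{prop:gluing}
Let $k_0,l_0\geq0$ and $K_0=k_0+2l_0\geq K_*$. There exist $\delta>0$, elements $h^\ff\in G_\ff$, and a nonempty open set $\mathcal{U}\subset(\rr\pp^n)^{k_0}\times(\cc\pp^n)^{l_0}$ with the following property.

Suppose we are given $p\in\mathcal{U}$ and, for each $\ff$, a $\delta$-chain $X^\ff$ over $\ff$ of length $2m_\ff\geq0$ starting at $h^\ff$. To these data we can associate a smooth real curve $\Sigma$ of type $\tc$, a real map $f:\Sigma\to\cc\pp^n$, and points $x_1,\dots,x_{K_0}$ and $x^\ff_{b,i}$ of $\Sigma$, so that the following hold.

(a) The map $f$ sends $x_1,\dots,x_{K_0}$ to the points of $p$ followed by the conjugates of the last $l_0$ of them. It sends $x_{b,i}^\ff$ to $[X^\ff_{b,i}]$, and
\[
\deg f\leq d(K_0)+(n-1)(m_\rr+2m_\cc).
\]

(b) Let $\Sigma,\Sigma'$ be associated with two sets of data with the same lengths, and let $m_\ff>0$. Suppose a biholomorphism $\Sigma\to\Sigma'$ takes each of $x_1,\dots,x_{K_0}$ and $x^\ff_{2m_\ff,1}$ to its counterpart, and takes the set of all $x_{b,i}^\ff$ onto its counterpart. Then it preserves the block index $b$ of these points.
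\end{prop}

\begin{proof}
\textbf{The core.} Let $d_0=d(K_0)$ and $\mm=\mm_{g,K_0}(d_0)$. Equip $\mm$, $\mm_{g,K_0}$ and $(\cc\pp^n)^{K_0}$ with the real structures which conjugate and exchange the labels $k_0+i$ and $k_0+l_0+i$, for $1\leq i\leq l_0$. The real points of $\mm$ are real maps with $k_0$ real marked points and $l_0$ conjugate pairs of marked points.

Those of type $\tc$ form an open subset of the real locus, and this subset is nonempty. Indeed, on a real curve of type $\tc$ with a real point $o$, the bundle $\oo(d_0o)$ is base point free, so $n+1$ generic real sections define such a map. As $\mm$ is smooth and irreducible, the subset is Zariski dense. By Theorem \ref{thm:LV} it contains a point $(\Sigma_0,x,f_0)$ at which $\ev$ is a submersion.

Identify a neighbourhood of the image of this point in $(\rr\pp^n)^{k_0}\times(\cc\pp^n)^{l_0}$ with a neighbourhood of $0\in\rr^{nK_0}$. A local section of $\ev$ over the real locus gives a smooth family of pointed real maps $f_\zeta:\Sigma_\zeta\to\cc\pp^n$ of type $\tc$ with $\ev(f_\zeta)=\zeta$. Let $\lc_\zeta=f_\zeta^*\oo(1)$, and let $\sigma_\zeta\in H^0(\lc_\zeta)\otimes\cc^{n+1}$ be the section defining $f_\zeta$.

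Choose a real point $o_\rr$ and a non-real point $o_\cc$ of $\Sigma_0$ which are unmarked and at which $f_0$ is an immersion. Near $o_\ff$, choose a holomorphic function $w$ on the universal curve over $\mm_{g,K_0}$ which vanishes at $o_\ff$ and is a coordinate on the fibers. We take it real for $\ff=\rr$. Trivialize $\lc_\zeta$ near $o_\ff$ using a real linear form on $\cc^{n+1}$. After rescaling $w$, for small $\zeta$ the set $|w|\leq1$ is a closed disc $D_\ff\subset\Sigma_\zeta$ on which the trivialization is defined. We may assume that $D_\rr$, $D_\cc$, its conjugate and the marked points are pairwise disjoint.

On $D_\ff$ the section $\sigma_0$ is a holomorphic map $\phi_0^\ff$ to $\cc^{n+1}$. Its value and derivative at 0 are linearly independent vectors of $\ff^{n+1}$. Since $n+1\geq3$, we can choose $h^\ff\in G_\ff$ taking $A_1$ and $B_0$ to these two vectors.

\textbf{Cauchy kernels.} We have $H^1(\lc)=0$ for every line bundle $\lc$ of degree $d_0$. Hence taking the residue at $w=y$ in $D_\ff$ gives a surjection $H^0(\lc(y))\to\cc$. As the point of $\mm$ and the small number $y$ vary, this is a surjection of holomorphic vector bundles. Choose a local splitting; for $\ff=\rr$, average it with its conjugate to make it real.

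We obtain meromorphic sections $S^\ff_{\zeta,y}$ of $\lc_\zeta$ whose only pole is at $y\in D_\ff$, with principal part $1/(y-w)$. For $(\zeta,y)$ in a fixed small compact neighbourhood of $(0,0)$, these sections are uniformly bounded outside $D_\ff$, and $S^\ff_{\zeta,y}-1/(y-w)$ is uniformly bounded on $D_\ff$. Nothing chosen so far depends on $\delta$.

\textbf{The fixed point.} Let $\mathcal{U}=\{|p|<\delta^5\}$. Given the data in the statement, let $\bb^\ff$ be the set $\bb$ of the chain $X^\ff$ (a point if $m_\ff=0$). Consider the compact convex set
\[
\Omega=\{|\zeta|\leq\delta^4\}\times\bb^\rr\times\bb^\cc .
\]
A point of $\Omega$ determines poles and residues by (\ref{eq:poles}), and so a real meromorphic section of $\lc_\zeta\otimes\cc^{n+1}$,
\[
\sigma=\sigma_\zeta+\sum_{b,i}S^\rr_{\zeta,y^\rr_{b,i}}r^\rr_{b,i}+\sum_{b,i}\Big(S^\cc_{\zeta,y^\cc_{b,i}}r^\cc_{b,i}+\overline{S^\cc_{\zeta,y^\cc_{b,i}}r^\cc_{b,i}}\Big).
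\]
The bar denotes the action of the real structure on sections.

On $D_\ff$ the section $\sigma$ has the form (\ref{eq:local}), for a holomorphic map $\phi^\ff$ which is real if $\ff=\rr$. By Lemma \ref{lem:estimates}(a) the norms of the residues sum to $O(\delta^5)$. Therefore
\[
\sup|\phi^\ff-\phi_0^\ff|\leq C(|\zeta|+\delta^5)\leq M\delta^4,
\]
with $M$ independent of $\delta$ and of the chains. For the same reason $\sigma$ does not vanish at the marked points $x_i$ of $\Sigma_\zeta$, and the tuple $\ev(\sigma)=([\sigma(x_i)])_i$ satisfies $\ev(\sigma)=\zeta+O(\delta^5)$.

Define a continuous map on $\Omega$ by
\[
\zeta\mapsto\zeta-\ev(\sigma)+p
\]
on the first factor, and by (\ref{eq:update}) with $\phi=\phi^\ff$ on the factor $\bb^\ff$. The new value of $\zeta$ is $O(\delta^5)$. By Corollary \ref{cor:selfmap} we can fix $\delta$, independently of $p$ and of the chains, so that this map takes $\Omega$ to itself. By Brouwer's theorem it has a fixed point. Choose one, and set $\Sigma=\Sigma_\zeta$ and $f=[\sigma]$. Let $x_{b,i}^\ff\in D_\ff$ be the point $w=y^\ff_{b,i}$.

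\textbf{The two properties.} At the fixed point $\ev(\sigma)=p$. The residue of $\sigma$ at $x_{b,i}^\ff$ is a nonzero multiple of $X^\ff_{b,i}$, so $f(x_{b,i}^\ff)=[X^\ff_{b,i}]$. The section $\sigma$ has $(n+1)(m_\rr+2m_\cc)$ simple poles. By Corollary \ref{cor:selfmap}, it vanishes to order at least $2m_\ff$ at a point of $D_\ff$, and by reality to order at least $2m_\cc$ at a point of the conjugate of $D_\cc$. Hence
\[
\deg f\leq d_0+(n+1)(m_\rr+2m_\cc)-2(m_\rr+2m_\cc),
\]
which proves (a).

In (b), the biholomorphism identifies two $K_0$-pointed curves. These are then the same fiber of the universal curve over $\mm_{g,K_0}$, and since there are no automorphisms the biholomorphism is the identity of that fiber. So it preserves $D_\ff$ and the coordinate $w$. By Lemma \ref{lem:estimates}(b), sorting the points $x_{b,i}^\ff$ by their distance from $x^\ff_{2m_\ff,1}$ in this coordinate recovers the blocks.
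\end{proof}

\section{\label{sec:tiling}Equidistributed configurations}

\subsection{Tilings}

In this subsection we fix $\ff$ and write $\mu=\mu_\ff$ and $G=G_\ff$. Let $U_1,\dots,U_t$ be nonempty open subsets of $\ff\pp^n$.

\begin{defn}
A \emph{tile with frame $h\in G$} is a $t$-tuple of distinct points $(p_1,\dots,p_t)$ with $p_i\in hU_i$ for all $i$.
\end{defn}

We will repeatedly use the following consequence of full support. If $V$ is a nonempty open set and $\varepsilon$ is small enough, then an $\varepsilon$-distributed set has at least a proportion $\mu(V)/2>0$ of its points in $V$.

\begin{lem}\label{lem:tiling}
There exist $\varepsilon_0>0$ and a finite set $\hh\subset G$ such that every $\varepsilon_0$-distributed set $Q$, whose cardinality is divisible by $t$, can be partitioned into tiles with frames in $\hh$.
\end{lem}

\begin{proof}
We set aside a reserve of tiles, tile most of the other points greedily, and then use the reserve to absorb what is left.

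Fix $i$. Since $G$ is 2-transitive, the open sets $hU_1$ which meet $U_i$ cover $\ff\pp^n$. Choose a finite subcover, indexed by $\hh_i\subset G$. For $h\in\hh_i$, a \emph{reserve tile for $(h,i)$} is a tile with frame $h$ whose first point lies in $U_i$. There are finitely many pairs $(h,i)$. Hence there is $\lambda>0$ such that, for all sufficiently small $\varepsilon_0$, we can choose in $Q$ at least $\lambda|Q|$ reserve tiles for every pair, all of them disjoint. Set these aside.

Let $\mathcal{K}$ be the set of measures $\nu$ with $0\leq\nu\leq\mu$ and total mass at least $\lambda$. It is weakly compact. We claim that for every $\nu\in\mathcal{K}$ there is $h\in G$ with
\begin{equation}\label{eq:positive}
\nu(hU_i)>0\qquad(1\leq i\leq t).
\end{equation}
Indeed, $\nu$ is absolutely continuous. In an affine chart $\ff^n$, let $x$ be a Lebesgue density point of the set where the density of $\nu$ is positive, and choose balls $U_i'\subset U_i\cap\ff^n$. For $s>0$ the map $y\mapsto x+sy$ is induced by some $h\in G$. Each $hU_i'$ fills a fixed proportion of a ball of radius $Cs$ around $x$, so (\ref{eq:positive}) holds for small $s$.

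For given $h$, condition (\ref{eq:positive}) is weakly open in $\nu$. So there is a finite set $\hh_0\subset G$ such that every $\nu\in\mathcal{K}$ satisfies it for some $h\in\hh_0$.

From the points outside the reserve, remove tiles with frames in $\hh_0$ for as long as possible. Let $R$ be the set that remains. We claim that $|R|<\lambda|Q|$ if $\varepsilon_0$ is small enough. Otherwise there is a sequence of counterexamples with $\varepsilon_0\to0$, along which the measures $|Q|^{-1}\sum_{x\in R}\delta_x$ converge weakly to some $\nu\in\mathcal{K}$. Take $h\in\hh_0$ satisfying (\ref{eq:positive}). Far along the sequence every $hU_i$ contains at least $t$ points of $R$. Then $R$ contains another tile, a contradiction.

The cardinality of $R$ is divisible by $t$. Split $R$ into parts $R_1,\dots,R_t$ of equal size. For $x\in R_i$, choose $h\in\hh_i$ with $x\in hU_1$ and an unused reserve tile for $(h,i)$. This is possible since $|R|<\lambda|Q|$. Replace the first point of that tile by $x$. The result is still a tile with frame $h$, and the released point lies in $U_i$.

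After doing this for every $x\in R$ we have released $|R|/t$ points in each $U_i$. They form tiles whose frame is the identity. So we can take $\hh=\{1\}\cup\hh_0\cup\dots\cup\hh_t$.
\end{proof}

\subsection{\label{sub:proof}Counting the curves}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t=3(n+1)$, the number of points in one period of the model. If $k=0$ put $k_0=0$. Otherwise choose $k_0\equiv k\bmod t$ with $K_*\leq k_0<K_*+t$. Define $l_0$ from $l$ in the same way. There are finitely many possibilities for $(k_0,l_0)$, so it suffices to find $\varepsilon$ and $c$ for one of them. Let $\delta$, $h^\ff$ and $\mathcal{U}$ be given by Proposition \ref{prop:gluing}. After shrinking $\mathcal{U}$, we may assume that it is a product of open subsets of the factors.

Consider a field $\ff$ for which $P_\ff$ is nonempty. The columns of $Y_1^\delta,\dots,Y_6^\delta$ span $t$ points of $\ff\pp^n$. Choose neighbourhoods $U_1,\dots,U_t$ of these points so small that any $p_i\in U_i$ are spanned by the columns of matrices within $\delta^6$ of $Y_1^\delta,\dots,Y_6^\delta$. Take any sequence of tiles in which the first frame is adjacent to $h^\ff$ and consecutive frames are adjacent. By periodicity, its points are the points of a $\delta$-chain starting at $h^\ff$, with six blocks for each tile.

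Let $\hh$ and $\varepsilon_0$ be given by Lemma \ref{lem:tiling}. Since $G_\ff$ is connected, there is a finite sequence $h^\ff,h^{(1)},\dots,h^{(J)}$ in which consecutive elements are adjacent, and such that every element of $\hh$ occurs among the $h^{(j)}$. None of these choices depends on $P$.

If $\varepsilon$ is small, we can choose the following distinct points of $P_\ff$: the $k_0$ (respectively $l_0$) entries of a point $p\in\mathcal{U}$, and one tile with each of the frames $h^{(1)},\dots,h^{(J)}$. We call this sequence of $J$ tiles the \emph{skeleton}. Only a bounded number of points have been chosen. So for small $\varepsilon$ the remaining set $Q$ is $\varepsilon_0$-distributed, and its cardinality is divisible by $t$.

Partition $Q$ into tiles with frames in $\hh$. Insert each of them into the skeleton, directly before a skeleton tile with the same frame. Consecutive frames remain adjacent. We obtain a $\delta$-chain starting at $h^\ff$ which ends with a skeleton tile, and which contains every point of $P_\ff$ not used in $p$ exactly once.

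If $P_\ff$ is empty we take the empty chain. Let $2m_\ff$ be the lengths of the two chains. Then $K=K_0+(n+1)(m_\rr+2m_\cc)$, and by (\ref{eq:step})
\[
d(K)=d(K_0)+(n-1)(m_\rr+2m_\cc).
\]
Proposition \ref{prop:gluing}(a) gives a real map of type $\tc$ and degree at most $d(K)$ through all $K$ points. By Lemma \ref{lem:generic}(a) it is the normalization of a real curve of degree $d(K)$. This proves (a).

Now suppose $K$ is rigid. Let $M_h$ be the number of tiles with frame $h$ in the partition of $Q$. For every $h\in\hh$ and $1\leq i\leq t$, we may permute the $i$-th points of these $M_h$ tiles arbitrarily, keeping $p$ and the skeleton fixed. The result is again a $\delta$-chain. Different choices of permutations give different assignments of block indices to the points of $P_\ff$.

A multinomial coefficient with $t|\hh|$ parts and total $|Q|$ is at most $(t|\hh|)^{|Q|}$. Since $|P_\ff|-|Q|$ is bounded, the number of choices is
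\[
\prod_{h\in\hh}(M_h!)^t\geq\frac{|Q|!}{(t|\hh|)^{|Q|}}\geq c^{|P_\ff|}\,|P_\ff|!\,,
\]
with $0<c<1$ independent of $P$. Doing this for both fields gives at least $c^Kk!\,l!$ pairs of chains, and a real curve for each pair.

Suppose two pairs give the same curve in $\cc\pp^n$. Both maps are normalizations of it, so they differ by a biholomorphism of the domains. By Lemma \ref{lem:generic}(b), each of the $K$ points has a unique preimage in each domain. The two sets of data have the same $p$, the same last tiles, and the same sets of chain points. So the biholomorphism satisfies the hypotheses of Proposition \ref{prop:gluing}(b). Every chain point therefore has the same block index in both pairs, and the two choices of permutations coincide. This proves (b).
\end{proof}

\section{Appendix. An upper bound for the complex count}

We bound $N_\cc(K)$ directly, since in positive genus it need not be a Gromov-Witten invariant. We use B\'ezout's inequality \cite[Example 8.3.1]{Fu}: the sum of the degrees of the irreducible components of an intersection of projective varieties is at most the product of their degrees.

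\begin{prop}\label{prop:upper}
There is $C=C(n,g)$ such that $N_\cc(K)\leq C^KK!$ for all large rigid $K$.
\end{prop}

\begin{proof}
Choose a family $\mathcal{C}\to\mathcal{S}$ of smooth projective curves of genus $g$ with a section $o$, in which every curve of genus $g$ occurs, and where $\mathcal{S}$ is a finite disjoint union of affine varieties. The complement $\mathcal{C}^\circ$ of the section is affine. Fix closed embeddings of $\mathcal{S}$ in an affine space, and of $\mathcal{C}^\circ$ in the product of $\mathcal{S}$ with an affine space.

After replacing $\mathcal{S}$ by an affine open cover, there are regular functions $\chi_0,\dots,\chi_g$ and $\psi_{2g+1},\dots,\psi_{4g+1}$ on $\mathcal{C}^\circ$ such that, on every fiber, the $\chi_i$ are a basis of $H^0(\oo(2g\,o))$ and $\psi_j$ has a pole of order exactly $j$ at $o$. Let $d=d(K)$ and $D=d+2g$. The $\chi_i$, together with the products $\psi_j\psi_{2g+1}^q$ of pole order at most $D$, form a basis of $H^0(\oo(Do))$ on every fiber. They are polynomials of degree at most $CK$ in the affine coordinates. Using this basis, nonzero $(n+1)$-tuples $F$ of sections are parameterized, up to scale, by $\cc\pp^r$ with $r\leq CK$.

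Let $\mathcal{Y}$ be the fiber product over $\mathcal{S}$ of $K+2g$ copies of $\mathcal{C}^\circ$, with points written $(x_1,\dots,x_K,z_1,\dots,z_{2g})$. It has dimension at most $K+C$, and is cut out of an affine space by at most $CK$ equations of bounded degree. So the degrees of its components sum to at most $C^K$.

Fix a generic tuple $p$, and regard each $p_i$ as a line in $\cc^{n+1}$. Let $\mathcal{X}\subset\mathcal{Y}\times\cc\pp^r$ be defined by $F(z_j)=0$ and $F(x_i)\in p_i$ for all $i,j$. These equations are linear in $F$ and have degree at most $CK$ on $\mathcal{Y}$. Under the embedding by forms of bidegree $(CK,1)$, the set $\mathcal{X}$ is thus open in a linear section of the closure of $\mathcal{Y}\times\cc\pp^r$. A component $\mathcal{Y}'$ of $\mathcal{Y}$ of dimension $e$ contributes
\[
\binom{e+r}{r}(CK)^e\deg\mathcal{Y}'
\]
to the degree of this closure. Hence $\mathcal{X}$ has at most $C^KK!$ irreducible components.

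Let $\mathcal{X}^\circ\subset\mathcal{X}$ be the open subset where the points $x_i,z_j$ are distinct, and where $F$ has no zeros as a section of $\oo(Do-\sum z_j)^{\oplus(n+1)}$. There $F$ defines a map of degree $d$ through $p$. We get a morphism from $\mathcal{X}^\circ$ to the fiber $\ev^{-1}(p)\subset\mm_{g,K}(d)$, which consists of $N_\cc(K)$ points.

This morphism is surjective. Indeed, for a map $f$ in the fiber, the bundle $\oo(Do)\otimes f^*\oo(-1)$ has degree $2g$, so it is base point free. It therefore has a reduced divisor $\sum z_j$ avoiding $o$ and the $x_i$, and $f$ is given by a tuple $F$ as above. It follows that $N_\cc(K)$ is at most the number of components of $\mathcal{X}$.
\end{proof}

\end{document}
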